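# Dirichlet's constant is asymptotically optimal for systems of linear forms of every shape

Claude

*Autonomous unpublished manuscript*

**Résumé.** Soit $c(m,n)$ la meilleure constante dans le théorème de Dirichlet pour $n$ formes linéaires en $m$ variables. Nous établissons que $c(m,n)^{1/(m+n)}$ tend vers $1$ quand $m+n$ tend vers l'infini, sans aucune condition sur le rapport $n/m$.

**Abstract.** Let $c(m,n)$ be the best constant in Dirichlet's theorem for $n$ linear forms in $m$ variables. We prove that $c(m,n)\ge\exp(-C(m+n)^{1-\theta})$ for all $m,n$, with absolute constants $C,\theta>0$. Hence $c(m,n)^{1/(m+n)}\to1$, uniformly in the shape of the system. The result comes from a geometrical construction: a lattice that remains an almost perfect packing of cubes along a whole diagonal orbit.

## 1. Introduction and results

### 1.1. The main result in brief

Write $|\cdot|$ for the maximum norm. For a real $n\times m$ matrix $A$, put
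$$c(A)=\liminf_{q\in\mathbb Z^m,\ |q|\to\infty}\ |q|^m\min_{p\in\mathbb Z^n}|Aq-p|^n,\qquad c(m,n)=\sup_A c(A).$$
Dirichlet's theorem gives $c(m,n)\le1$, and Hurwitz proved that $c(1,1)=1/\sqrt5$. Finding the other constants is an old open problem; see Szekeres [Sz] for the case $m=1$.

Even their exponential order in $d=m+n$ has remained undetermined. The $d$-th roots of the classical upper bounds tend to $1$, whereas the published lower bounds known to us decay at least exponentially. We determine this order for all shapes at once.

**Theorem 1 (Main Theorem).** *Let $\theta=10^{-4}$. There is an absolute constant $C$ such that, for all $m,n\ge1$,*
$$c(m,n)\ge\exp\big(-C(m+n)^{1-\theta}\big).$$
*In particular, $c(m,n)^{1/(m+n)}\to1$ as $m+n\to\infty$.*

The theorem covers, for example, the shapes $(n-1,n)$, $(\lfloor\sqrt n\rfloor,n)$ and $(2,n)$. Uniformity is the main difficulty. When $m$ and $n$ are coprime, a system cannot be assembled from smaller systems of the same ratio. Its parts must keep exchanging volume, and the resulting errors must be controlled forever.

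### 1.2. The example of one number

The lattice generated by $(1,0)$ and $(1/N,1)$ is a horizontal shear of $\mathbb Z\oplus\mathbb Z$. It is also a vertical shear of $N^{-1}\mathbb Z\oplus N\mathbb Z$. Under the flow $(x,y)\mapsto(e^tx,e^{-t}y)$, the first shear is small at early times and the second is small at late times. This is one step of a continued fraction, with partial quotient $N$.

By Hajós's theorem, a perfect lattice packing of cubes is triangular for some order of the coordinates. In the plane there are only two orders. In high dimension there are many, and we shall use a different one in each short interval of time.

### 1.3. Notation and statements

Let $\mathbb R^d=X\oplus Y$ with $X=\mathbb R^n$ and $Y=\mathbb R^m$. Put
$$\rho=n/m,\qquad a_t(x,y)=(e^tx,e^{-\rho t}y).$$
The Euclidean norm and its operator norm are written $\|\cdot\|$. For a lattice $\Gamma$, we write $\det\Gamma$ for its covolume in its span, $\lambda(\Gamma)$ for its minimum in the norm $|\cdot|$, $\mu(\Gamma)$ for its Euclidean covering radius, and $\Gamma^*$ for its dual. We call $\Gamma$ *admissible* if $\lambda(\Gamma)\ge1$.

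All implied constants are absolute, and $d$ is assumed large. The notation $A\lesssim B$ means $A\le e^{O(\log^2d)}B$, and $A\approx B$ means $A\lesssim B\lesssim A$.

**Theorem 2 (Orbit Theorem).** *If $m\le n$, there is a lattice $\Lambda\subset\mathbb R^d$ with $\det\Lambda\le\exp(O(d^{1-\theta}))$ such that $a_t\Lambda$ is admissible for all $t\ge0$.*

For the next statement, let $V=\{1,\dots,w\}^2$, the first coordinate being the *column*. Let $\Delta_1,\dots,\Delta_M$ be positive diagonal matrices on $\mathbb R^V$ whose entries depend only on the column. A *run* of $\Delta_j$ is the product of its values over a possibly empty set of consecutive columns.

**Theorem 3 (Several Orders).** *There are matrices $T_j,T'_j$ for $1\le j\le M$, total orders $\prec_0,\dots,\prec_M$ on $V$, and a subspace $W\subset\mathbb R^V$ with the following properties.*

**a)** *The matrix $\Phi_j=T'_1\cdots T'_jT_{j+1}\cdots T_M$ is lower triangular for $\prec_j$, with diagonal $\Delta_1\cdots\Delta_j$. Every $\prec_j$ induces the natural order on each column.*

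**b)** *All the $\Phi_j$ agree on $W$. This subspace is defined by at most $2M^2w$ equations, each a sum of distinct rows of some $(\mathrm{Id}-\Delta_j)T_{j+1}\cdots T_M$.*

**c)** *Every entry of $T_j$, $T'_j$ and $T_j^{-1}$ is a run of $\Delta_j$ or a difference of two runs. The same holds for $(T'_j)^{-1}$ with inverses of runs.*

We use a) as follows. If $z\in\mathbb Z^V\setminus\{0\}$, the first nonzero coordinate of $\Phi_jz$ for $\prec_j$ is an integer multiple of the corresponding diagonal entry.

### 1.4. A numerical example

The matrices
$$\begin{pmatrix}1&0\\1/3&1\end{pmatrix},\qquad\begin{pmatrix}2/3&1/2\\0&3/2\end{pmatrix}$$
are triangular for opposite orders and have different diagonals, yet their difference has rank one. The same can be arranged in any size. Theorem 3 superposes such pairs along the lines of a grid.

### 1.5. Plan of the paper

We go from the conclusion back to the basic construction.

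- **Section 2** deduces Theorem 1 from Theorem 2.
- **Section 3** turns certain broken orbits into true orbits.
- **Sections 4 and 5** admit Theorem 3 and prove Theorem 2, for $\rho\le\kappa$ and for $\rho>\kappa$ respectively, where $\kappa=\lfloor d^{1/200}\rfloor$.
- **Section 6** proves Theorem 3.
- **Section 7** discusses related work.

## 2. Demonstration of the Main Theorem

An *upper shear* is a map $(x,y)\mapsto(x+Uy,y)$, and a *lower shear* is a map $(x,y)\mapsto(x,y+Sx)$. The conjugation $h\mapsto a_tha_{-t}$ multiplies $U$ by $e^{(1+\rho)t}$ and $S$ by $e^{-(1+\rho)t}$. Let $\mathcal P$ be the group of invertible linear maps preserving $Y$. Every matrix near the identity is carried into $\mathcal P$ by left multiplication by a small upper shear.

Badly approximable matrices exist in every shape [Sc], so we may assume $d$ large. Rescale the lattice of Theorem 2 to covolume $1$, and take a limit point of its forward orbit by Mahler's compactness theorem. We obtain a unimodular lattice $\Lambda_0$ with
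$$\lambda(a_t\Lambda_0)\ge r\quad(t\in\mathbb R),\qquad r^d\ge\exp(-O(d^{1-\theta})).$$
Reversing time and exchanging $X$ with $Y$ gives such a lattice when $m>n$ as well.

Put $\Lambda_A=\{(Aq-p,q)\}$. Expanding horospheres equidistribute [KM], so the lattices $a_\tau\Lambda_A$ are dense among unimodular lattices. Absorbing an upper shear into $A$, we find $A$ and $\tau$ with $a_\tau\Lambda_A=h\Lambda_0$, where $h\in\mathcal P$ is as close to the identity as we wish. Hence, for any given $\varepsilon>0$, we can arrange
$$\lambda(a_t\Lambda_A)\ge(1-\varepsilon)r\qquad(t\ge\tau).$$

For large $q$, choose $t\ge\tau$ with $e^{-\rho t}|q|=(1-2\varepsilon)r$. Then $e^t|Aq-p|\ge(1-\varepsilon)r$ for every $p$. Therefore $|q|^m|Aq-p|^n\ge((1-2\varepsilon)r)^d$. Letting $\varepsilon\to0$ proves Theorem 1. ∎

## 3. From broken orbits to true orbits

### 3.1. Reduced bases and exchanges

Seysen [Se] proved that every lattice of rank at most $d$ has a basis with $\|b_i\|\,\|b_i^*\|\lesssim1$ for all $i$, where $(b_i^*)$ is the dual basis. We call such a basis *reduced*.

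After its vectors are normalized, its matrix and the inverse matrix have norm $\lesssim1$. Its sorted lengths are therefore $\approx$ the successive minima, and $\mu(\Gamma)\lambda(\Gamma^*)\approx1$.

A lattice is *split* if it has the form $L\oplus L'$ with $L\subset X$ and $L'\subset Y$. Bases are written as matrices of columns.

**Lemma 1 (Exchange).** *Let $(H,C)$ be a basis of $L\subset X$ and $(H',B)$ a basis of $L'\subset Y$, where $C$ and $B$ have equally many columns. Let $N$ be a nonsingular integer matrix of that size. Let $u^+$ be the upper shear with $UB=CN^{-1}$, $UH'=0$, and $u^-$ the lower shear with $SCN^{-1}=B$, $SH=0$. Then*
$$u^+(L\oplus L')=u^-\big(\langle H,CN^{-1}\rangle\oplus\langle H',BN\rangle\big).$$

*Proof.* Both sides contain $H$, $H'$ and $B+CN^{-1}$. The remaining generators are $C$ on the left and $BN$ on the right, and $C+BN=(B+CN^{-1})N$. ∎

### 3.2. The Steering Lemma

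Fix $0<\eta\le\exp(-d^\theta)$. A *path* is a family of lattices $\Gamma_t$, $t\ge0$, that follows the flow except at two kinds of events.

- A *jump* replaces $\Gamma$ by $h\Gamma$, where $h$ is of our choice and $\|h-\mathrm{Id}\|\lesssim\eta$.
- A *reset* $(I,J)$, for coordinate sets $I,J$ of our choice, replaces $\Gamma$ by $(\mathrm{Id}+F)\Gamma$. Here $F$ is dictated to us. It preserves $X$ and $Y$, and is supported on the rows $I$ and columns $J$.

Several events may occur in succession at one instant. We impose two rules.

1. Each unit interval of time contains at most $d^{10}$ events.
2. Each matrix entry in the two diagonal blocks is covered by a reset in every interval of length $d^{10}$.

**Lemma 2 (Steering).** *The matrices $F$ can be dictated so that, as long as the rules are respected,*
$$\|F\|\le\eta^{2/3},\qquad \tfrac12\le\det\Gamma_t/\det\Gamma_0\le2.$$
*If the path continues forever and is admissible between events, then some lattice of covolume at most $e\det\Gamma_0$ has an admissible forward orbit.*

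*Proof.* We carry along a matrix $p\in\mathcal P$, initially the identity, with block diagonal part $g$. Between events, $p$ is conjugated by the flow.

At a jump $h$, replace $p$ by $uph^{-1}$, where $u$ is the upper shear that puts this product in $\mathcal P$. At a reset $(I,J)$, dictate the $I\times J$ part of $g-\mathrm{Id}$ as $F$, and replace $p$ by $p(\mathrm{Id}+F)^{-1}$. Thus $p\Gamma_t$ follows the flow, except for the shears $u$.

Suppose that $\|p-\mathrm{Id}\|\le\eta^{2/3}$ so far. Then each $u$ satisfies $\|u-\mathrm{Id}\|\lesssim\eta$, and a jump changes $p$ by $\lesssim\eta$. A reset replaces $p$ by $p-F+O(\eta^{4/3})$.

The two rules now give $\|g-\mathrm{Id}\|\lesssim\eta$. The lower left block is contracted by at least $e^{-2}$ per unit time, so it is also $\lesssim\eta$. These bounds are stronger than the assumed one, which therefore persists. Since $\det(p\Gamma_t)$ is constant, the first assertions follow.

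Let $u_i$ be the shear applied at time $t_i$. The product $\prod_i a_{-t_i}u_ia_{t_i}$ converges; let $\Lambda$ be its image of $\Gamma_0$. Then
$$a_t\Lambda=\Big(\prod_{t_i>t}a_{t-t_i}u_ia_{t_i-t}\Big)p\,\Gamma_t .$$
The matrix in front of $\Gamma_t$ is within $\eta^{1/2}$ of the identity. So $(1+1/d)\Lambda$ has an admissible forward orbit. ∎

**Lemma 3 (Free reset).** *Suppose that $\Gamma$ is a direct sum of lattices in coordinate subspaces, and that two summands satisfy $\mu(\Gamma_I)\le\eta\lambda(\Gamma_J)$. Then a reset $(I,J)$ can be undone by a jump.*

*Proof.* Let $F'$ send each vector $b$ of a reduced basis of $\Gamma_J$ to a point of $\Gamma_I$ nearest to $Fb$, and let it vanish on the other summands. Then $\|F'-F\|\lesssim\eta$, and
$$(\mathrm{Id}+F'-F)(\mathrm{Id}+F)\Gamma=(\mathrm{Id}+F')\Gamma=\Gamma.\qquad∎$$

It remains to construct admissible paths with $\log\det\Gamma_0=O(d^{1-\theta})$.

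## 4. Demonstration of the Orbit Theorem (the case $\rho\le\kappa$)

We cut the coordinates into blocks. Each block carries a dense packing with a long but finite life. The blocks are rebuilt in turn, using a reserve of volume that passes from one to the next.

Put $\eta=e^{-\kappa}$ and $\sigma=\exp(\kappa^5)$. A set of $D$ coordinates, $n'$ of them in $X$ and $m'$ in $Y$, is *balanced* if
$$D\ge\kappa^{190},\qquad |n'-\rho m'|\le\kappa^{10}.$$
Then $n',m'\ge D/(3\kappa)$. The *scale* of a lattice in these coordinates is $s=(\det\Gamma)^{1/D}$. Over a time $\kappa^{16}$, the flow changes it by a factor $1+o(1)$. The lattice is *round* if $\lambda(\Gamma)\approx\mu(\Gamma)\approx s$.

### 4.1. A packing with a long life

**Lemma 4.** *On any balanced set there is a lattice $G$ with $\det G\le e^{D/\kappa}$ such that $a_tG$ is admissible and $\mu(a_tG)\lesssim1$ for $0\le t\le\kappa^{16}$.*

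*Proof.* **A lattice of small corank.** Put
$$w=\lfloor\sqrt{D-D/\kappa^2}\rfloor,\qquad h=\kappa^{-4},\qquad M=\kappa^{20}.$$
Fill the grid $V$ with some of the coordinates. Column $c$ receives $Y$-coordinates if $\lfloor c/(1+\rho)\rfloor>\lfloor(c-1)/(1+\rho)\rfloor$, and $X$-coordinates otherwise. There are enough of both kinds. Over consecutive columns, the rates $1$ and $-\rho$ have a sum of absolute value at most $1+\rho$.

Apply Theorem 3 with every $\Delta_j$ equal to $a_{-h}$, its entries rounded to multiples of $1/d$. All runs are $O(1)$. If $|t-jh|\le h$, the diagonal entries of $a_t\Phi_j$ are $1+O(\kappa^{-3})$. So, for a suitable constant $C_0$, the lattice
$$H=(1+C_0\kappa^{-3})\,\Phi_0(W\cap\mathbb Z^V)$$
has $a_tH$ admissible for $0\le t\le\kappa^{16}$.

By b) and c), we have $\|\Phi_0^{-1}\|\le d^{O(M)}$, and $W$ is defined by at most $2M^2w$ integer equations with coefficients at most $d^{O(M)}$. Apply the identity
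$$\det A(W\cap\mathbb Z^V)=|\det A|\cdot\det A^{-\mathsf T}(W^\perp\cap\mathbb Z^V)$$
with $A=a_t\Phi_0$. It gives $\det(a_tH)\le e^L$, where
$$L=O(\kappa^{61}\sqrt D+D/\kappa^3)=O(D/\kappa^3).$$
We may take $L\ge D/\kappa^3$. The corank $r$ of $H$ in $\mathbb R^D$ lies between $D/\kappa^2$ and $2D/\kappa^2$.

Every central $k$-dimensional section of $[-1,1]^D$ has volume at least $2^k$ (Vaaler [V]). By Minkowski's theorem, every sublattice of $a_tH$ therefore has covolume at least $1$. By duality, every sublattice of $(a_tH)^*$ has covolume at least $e^{-L}$.

Consider the vectors of $(a_tH)^*$ of length at most $d^{-3}$. In the lattice that they generate, their Voronoi cells lie in a ball of radius $d^{-2}$. Hence there are at most $e^L$ such vectors.

**A random completion.** Let $E$ be the span of $H$. Choose a Haar random lattice in $\mathbb R^D/E$, and lift a basis of it with independent uniform offsets in $E/H$. Together with $H$, the lifts generate a lattice $G$. We normalize the quotient so that $\det G=d^{2r}$, which is at most $e^{D/\kappa}$.

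For fixed $t$, the lattice $a_tG$ is a random completion of $a_tH$ of the same kind. Its projection $\Sigma$ on $(a_tE)^\perp$ has covolume $d^{2r}e^{O(L)}$.

By Siegel's mean value theorem, the expected number of nonzero points of a random lattice in a set is the volume of the set divided by the covolume. So $\Sigma$ has a nonzero vector of length at most $d$ with probability at most $(2/d)^re^{O(L)}$.

The lattice $(a_tG)^*$ projects onto $(a_tH)^*$ with kernel $\Sigma^*$. The fibre over a nonzero vector is a uniformly random coset of $\Sigma^*$. By the count above, $(a_tG)^*$ has a nonzero vector of length at most $d^{-3}$ with probability at most
$$e^{O(L)}(2d^{-3})^rd^{2r}=(2/d)^re^{O(L)}.$$

Since $L=o(r)$, we can avoid both events at all the $M+1$ times $jh$. Between consecutive times, lengths change by a factor less than $2$. Thus a vector of $a_tG$ in the open unit cube lies in $a_tH$, and so it is zero. Also $\lambda((a_tG)^*)\gtrsim1$, which gives $\mu(a_tG)\lesssim1$. ∎

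### 4.2. Three lemmas for taking a packing apart

These lemmas hold for the flow and for the reversed flow. We write either one as $(x,y)\mapsto(e^{\alpha t}x,e^{-\beta t}y)$, with $1\le\alpha,\beta\le\kappa$. Now $n'$ and $m'$ denote the expanding and contracting dimensions, so that $|\alpha n'-\beta m'|\le\kappa^{10}$.

A *random shear* is $(x,y)\mapsto(x+Uy,y)$, where the entries of $U$ are independent and uniform in $[-\eta,\eta]$. It is a jump, and
$$\Pr\big(|x+Uy|\le R\big)\le\big(R/(\eta|y|)\big)^{n'}.\tag{4.1}$$

**Lemma 5 (Sharing the reserve).** *Let $B,B'$ be disjoint balanced sets of the same size $D$. Let $G_1\subset\mathbb R^B$ have $\mu(G_1)\lesssim1$ and stay admissible for a time $T=\kappa^3$. After one jump, $G_1\oplus\sigma\mathbb Z^{B'}$ stays admissible for a time $T$, and then satisfies $\lambda\ge\eta^{-2}$ and $\mu\le\sigma^2$.*

*Proof.* Use a random shear from the contracting coordinates of $B$ to the expanding coordinates of $B'$. It preserves the sublattice $\sigma\mathbb Z^{B'}$ and the quotient $G_1$. The sublattice keeps a minimum larger than $e^T$. This gives admissibility, and the bound on $\mu$ is immediate.

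At most $(3\eta^{-2})^D$ nonzero vectors of $G_1$ have norm less than $\eta^{-2}$ at time $T$. Fix one. At time $0$ it has $|x|<1$, hence $|y|\ge1$. Condition on all columns of $U$ except the one where $|y|$ is attained. At time $T$, its offset in $B'$ is then uniform in a cube of side at least $\eta e^T$.

At that time, the points of the sublattice with contracting part smaller than $\eta^{-2}$ have $e^T$-separated expanding parts. So our vector has a lift of norm less than $\eta^{-2}$ with probability at most $(6\eta^{-3}e^{-T})^{D/(3\kappa)}$. The sum of these probabilities is at most $\exp(O(\kappa D)-\kappa^2D/3)<1$. ∎

**Lemma 6 (Rounding).** *Let $\Gamma$ be a lattice on a balanced set, with $\lambda(\Gamma)\ge\eta^{-2}$ and $\mu(\Gamma)\le\sigma^2$. Let $\kappa^7\le T\le\kappa^8$. After one jump, it stays admissible for a time $T$ and is then round.*

*Proof.* We use a random shear.

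**Admissibility.** It suffices to exclude nonzero vectors with $|x+Uy|\le3e^{-\alpha t}$ and $|y|\le3e^{\beta t}$, for $t\in\kappa^{-1}\mathbb Z\cap[0,T]$. Such a vector has $|x|\le|y|$ and $|y|\ge\eta^{-2}$.

There are at most $(3\eta^2z)^D$ candidates with $z/2<|y|\le z$, and we need only consider $z\le6e^{\beta t}$. By (4.1), they contribute a probability at most
$$(3\eta^2z)^{m'}(18\eta e^{-\alpha t})^{n'}\le(18\eta)^De^{\kappa^{18}}.$$
The sum over $t$ and dyadic $z$ is $o(1)$.

**Roundness.** Here we use only $\lambda(\Gamma)\ge\sigma^{-3}$ and $\mu(\Gamma)\le\sigma^3$. Let $s$ be the scale, and put $R=e^{-\alpha T}s/d^3$. A nonzero vector with $|x+Uy|\le R$ and $|y|\le e^{\beta T}s/d^3$ satisfies $|y|\ge\sigma^{-3}$ and $|x|\le2d\eta|y|$.

The candidates with $|y|\le\sigma^4$ contribute at most $\sigma^{O(D)}e^{-Tn'}=o(1)$.

For $z\ge\sigma^4$, the box $|x|\le2d\eta z$, $|y|\le z$ has half-sides larger than $\mu(\Gamma)$. It therefore contains at most $(8d\eta z)^{n'}(4z)^{m'}s^{-D}$ lattice points. The candidates with $z/2<|y|\le z$ contribute at most
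$$(16dR)^{n'}(4z)^{m'}s^{-D}\le(16/d^2)^De^{\kappa^{18}}.$$
Hence the minimum at time $T$ is at least $s/d^3$ with probability $1-o(1)$.

The dual lattice satisfies the same two hypotheses and undergoes a random shear for the reversed flow. Its minimum at time $T$ is therefore at least $1/(sd^3)$ with probability $1-o(1)$. The two bounds give roundness. ∎

Call a basis *moderate* if its matrix is $\sqrt\sigma A$ with $\|A^{\pm1}\|\le e^{O(\kappa^2)}$. A lattice with a moderate basis stays admissible for any time $O(\kappa^3)$.

**Lemma 7 (Splitting).** *A round lattice of scale $\sqrt\sigma\,e^{O(\kappa)}$ can be led in time $2\kappa$, along an admissible path with two jumps, to a split lattice whose summands have moderate bases.*

*Proof.* Take a reduced basis of the lattice at time $\kappa$. It is moderate. Let $A$ be its normalized matrix.

Choose $m'$ columns whose contracting parts form a matrix $C$ of largest absolute determinant, and put them last. By Cramer's rule, the contracting rows of $A$ are $C(C_1,\mathrm{Id})$, where the entries of $C_1$ have absolute value at most $1$. These rows have a right inverse of norm $\lesssim1$, so $\|C^{-1}\|\lesssim1$.

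Block elimination gives $A=u^+u^-\operatorname{diag}(A',C)$, where $(A')^{-1}$ is a block of $A^{-1}$. All three factors and their inverses have norm $\lesssim1$.

Transported to time $0$, the shear $u^+$ is within $\lesssim\eta^2$ of the identity. So is $u^-$ transported to time $2\kappa$. We remove them by jumps at these two times. ∎

### 4.3. The path

Put $\ell=\kappa^8$. Form $\ell$ blocks, each with $\lfloor n/(\ell+\kappa^2)\rfloor$ coordinates in $X$ and $\lfloor m/(\ell+\kappa^2)\rfloor$ in $Y$. Let $Z$ be the set of remaining coordinates. Blocks, unions of two blocks, and $Z$ are balanced. Moreover, the $Y$-dimension of $Z$ is at least the $X$-dimension of two blocks, and likewise with $X$ and $Y$ exchanged.

Take $G$ from Lemma 4. Time is divided into epochs of length $T_0=2\kappa^7+3\kappa^3+4\kappa$. At the start of each epoch, the lattice is the direct sum of:

- $\sigma\mathbb Z^{B'}$ on one block $B'$;
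- copies of $a_{\kappa^3+jT_0}G$, for $0\le j\le\ell-2$, on the other blocks;
- a lattice on $Z$, initially $\eta^2\sqrt\sigma\,\mathbb Z^Z$.

By the covolume assertion of Lemma 2, the scale on $Z$ at these times is $(1+o(1))\eta^2\sqrt\sigma$.

Let $B$ be the oldest block and put $J=B\cup B'$. The other blocks follow the flow. On $J$, we must reach $a_{\kappa^3}G$ on $B'$ together with $\sigma\mathbb Z^B$ on $B$.

**First stage.** Apply Lemma 5 on $J$, and then Lemma 6 with $T=\kappa^7$. The result is round, of scale $(1+o(1))\sqrt\sigma$. We make the lattice on $Z$ round at the same instant, by starting Lemma 6 at the end of the previous second stage, or at time $0$ in the first epoch.

At this instant, Lemma 3 provides free resets $(Z,J)$, $(B'',J)$ and $(B'',Z)$, for every block $B''$ outside $J$. We also make the resets $(J,J)$ and $(Z,Z)$, which preserve roundness. Then we apply Lemma 7 on $J$ and on $Z$. Let $P,P'$ be the resulting moderate bases of the $X$-part and the $Y$-part of $J$.

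**Third stage.** We describe it before the second. Starting from the lattice required on $J$ at the end of the epoch, apply Lemmas 5, 6 and 7 to the reversed flow, again with $T=\kappa^7$ in Lemma 6. Read forwards, this is an admissible path to the required lattice from a split lattice with moderate bases $Q,Q'$.

**Second stage.** We pass from $(P,P')$ to $(Q,Q')$ in time $T=\kappa^3$. Let $N,N'$ be integer matrices nearest to $e^TQ^{-1}P$ and $e^{\rho T}(P')^{-1}Q'$. From the moderate bases on $Z$, select $X$-vectors $R$, as many as in $P'$, and $Y$-vectors $R'$, as many as in $P$.

Apply Lemma 1 to the columns $(P,R)$ and $(R',P')$, with the matrix $\operatorname{diag}(N,N')$. The shear $u^+$ at the start, and the shear $u^-$ transported to the end, are both within $e^{O(\kappa^2)-T}\le\eta$ of the identity. We insert the first and remove the second by jumps.

The bases on $J$ are now $e^TPN^{-1}$ and $e^{-\rho T}P'N'$. They differ from $Q,Q'$ by a relative error $e^{O(\kappa^2)-T}$, which one more jump removes. On $Z$, both $\lambda$ and $\mu$ are $\sqrt\sigma\,e^{O(\kappa^4)}$, so Lemma 6 can be restarted there.

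The path is admissible and respects rule 1. In $\ell$ epochs every pair of blocks, including $Z$, is reset, so it respects rule 2. Finally,
$$\log\det\Gamma_0=O\big(d/\kappa+\kappa^2(d/\ell)\log\sigma\big)=O(d/\kappa).$$
Lemma 2 proves Theorem 2 for $\rho\le\kappa$. ∎

## 5. Demonstration of the Orbit Theorem (the case $\rho>\kappa$)

Now $Y$ has small dimension, so we can afford a sparse lattice there. Its basis vectors are used to refine the lattice in $X$ continually. Put
$$M=\lfloor\kappa^{1/50}\rfloor,\quad w=M^{12},\quad r=wM^4,\quad b=w^2+r,$$
$$\gamma=2^{1/w},\quad K=\gamma^r=2^{M^4},\quad N=\gamma^b=2^wK,\quad\eta=e^{-M^3}.$$
Note that $b^2=o(\rho)$.

### 5.1. Two chains of lattices

**Lemma 8.** *There are lattices $A_0\subset A_1\subset\cdots$ in $\mathbb R^{w^2}$, with cyclic quotients of order $2^w$, such that each $\gamma^jA_j$ is admissible, has covolume $e^{O(w^2/M)}$, and has covering radius at most $e^{O(M^2\log M)}$.*

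*Proof.* Choose $\alpha=2^{1/M}(1+O(M^{-2}))$ as a quotient of two odd integers of size $O(M^2)$. Divide the columns into classes $1,\dots,M$ by their residue modulo $M$.

Apply Theorem 3 with $\Delta_i$ equal to $\alpha^{M-1}$ on class $i$ and to $\alpha^{-1}$ elsewhere. Every run is $\alpha^k$ with $|k|\le M$. Hence there is an odd integer $R=e^{O(M^2\log M)}$ such that all the matrices $R\Phi_i^{\pm1}$ are integral. Put
$$\Gamma=\Phi_0\big((W\cap\mathbb Z^V)+R^2\mathbb Z^V\big).$$
Then $\Gamma\subset\Phi_i\mathbb Z^V$ for all $i$. Also $R^3\mathbb Z^V\subset\Gamma\subset R^{-1}\mathbb Z^V$, and $\det\Gamma\le R^{4M^2w}$.

Next we define lattices $P_j$, starting from $P_0=\mathbb Z^V$. Each is a direct sum, over the columns, of lower triangular lattices. To *halve* a column with triangular basis $c_1,\dots,c_w$, replace this basis by
$$v_w=c_w/2,\qquad v_k=(c_k+v_{k+1})/2\quad(k<w).$$
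This halves the diagonal, and the quotient is cyclic of order $2^w$, generated by $v_1$. We obtain $P_{j+1}$ from $P_j$ by halving one column. The columns are taken class by class, and this cycle of length $w$ is repeated.

Put $A_j=\Gamma+R^3P_j$. Modulo $R^3\mathbb Z^V$, the first summand has odd order and the second is a $2$-group. So $A_{j+1}/A_j\cong P_{j+1}/P_j$.

Let $j=kw+iw/M$ with $0\le i<M$, and let $x\in A_j$ be nonzero. Consider its first nonzero coordinate $x_v$ for $\prec_i$. Put $\epsilon=1$ if the class of $v$ is at most $i$, and $\epsilon=0$ otherwise.

Since $x\in\Phi_i\mathbb Z[1/2]^V$, we have $x_v\in\alpha^{M\epsilon-i}\mathbb Z[1/2]$. The earlier coordinates of its column vanish and $Rx\in P_j$, so $Rx_v\in2^{-k-\epsilon}\mathbb Z$. As $R$ and $\alpha$ are $2$-adic units,
$$x_v\in\alpha^{M\epsilon-i}2^{-k-\epsilon}\mathbb Z.$$
Therefore $\lambda(A_j)\ge(1-O(1/M))\gamma^{-j}$. By inclusion, the same estimate holds for every $j$.

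We also have $\det(\gamma^jA_j)=\det\Gamma$ and $\mu(A_j)\le R^3w\,2^{-\lfloor j/w\rfloor}$. A common dilation by $1+O(1/M)$ finishes the proof. ∎

For the shears of Lemma 1 to be small, each refinement must subdivide widely spaced layers. We arrange this with $r$ extra coordinates.

**Lemma 9.** *There are lattices $L_j\subset\mathbb R^b$, vectors $v_j$ and linear forms $\varphi_j$, for $j\ge0$, with the following properties.*

**a)** *The lattice $\gamma^jL_j$ is admissible, has covolume $e^{O(b/M)}$ and covering radius $\lesssim K$, and contains two independent vectors of length at most $2$.*

**b)** *With $H_j=L_j\cap\ker\varphi_j$, we have*
$$L_j=H_j\oplus\mathbb ZNv_j,\qquad L_{j+1}=H_j\oplus\mathbb Zv_j,\qquad\varphi_j(Nv_j)=1.$$

**c)** *$\gamma^j\|v_j\|\le\eta^{-1}$ and $\gamma^{-j}\|\varphi_j\|\le\eta^3$.*

*Proof.* Put $\psi_0=\dots=\psi_{r-1}=0$ and $\psi_{j+r}=K\psi_j+\chi_j$, where $\chi_j\in A_j^*$ generates $A_j^*/A_{j+1}^*$. By choosing $\chi_j$ within its coset, we ensure that $\|\psi_{j+r}\|\le\mu(A_{j+1}^*)\lesssim\gamma^j$.

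On $\mathbb R^{w^2}\times\mathbb R^r$, define
$$\varphi_i(x,z)=\psi_i(x)+\gamma^{i-r}z_{i\bmod r},$$
$$L_j=\{(x,z):x\in A_j,\ \varphi_i(x,z)\in\mathbb Z\text{ for }j\le i<j+r\}.$$
The lattice $\gamma^jL_j$ projects onto $\gamma^jA_j$. The kernel is rectangular, with sides $\gamma,\gamma^2,\dots,\gamma^r$. This proves a).

Since $\varphi_{j+r}=K\varphi_j+\chi_j$, we have $L_j\subset L_{j+1}$. Comparing covolumes, the index is $N$.

The form $\chi_j$ defines a faithful character of $A_{j+1}/A_j$. So there is $x\in A_{j+1}$ with $\chi_j(x)\equiv-2^{-w}\pmod1$ and $\|x\|\le\mu(A_j)$. Determine $v_j=(x,z)$ by
$$\varphi_j(v_j)=1/N,\qquad\varphi_i(v_j)=0\quad(j<i<j+r).$$
Then $\varphi_{j+r}(v_j)\in\mathbb Z$. Thus $v_j$ lies in $L_{j+1}$ and has order $N$ modulo $L_j$, which proves b).

Finally, $\|z\|\lesssim\|x\|+\gamma^{-j}$ and $\|\varphi_j\|\lesssim\gamma^j/K$. This proves c). ∎

### 5.2. The timetable

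Write $n=\ell b+b_0$ with $1\le b_0\le b$. Cut $X$ into blocks $B_1,\dots,B_\ell$ of size $b$ and one block $B_0$ of size $b_0$. We start from
$$\Gamma_0=(\gamma^3L_0)^\ell\oplus2\sqrt N\,\mathbb Z^{b_0}\oplus\eta^{-2}\mathbb Z^m .$$
Since $m<n/M^{50}$, we have $\log\det\Gamma_0=O(d/M)$.

Time is divided into *ticks* of length $(\log N)/\rho$. In one tick, $Y$ shrinks by the factor $N$. We maintain a basis $y_1,\dots,y_m$ of the lattice in $Y$ such that, at the boundaries of ticks,
$$\|y_l\|\approx\eta^{-2},\qquad\|y_l^*\|\lesssim\eta^2.\tag{5.1}$$
This is verified in 5.4.

A *slot* is one use of Lemma 1, between a single $y_l$ and a single basis vector of one block. It begins with the jump $u^+$ and ends with the removal of $u^-$. Slot number $k$ uses the vector $y_l$ with $l\equiv k\pmod m$, and occupies tick $\lfloor k/m\rfloor$.

A *period* consists of $n$ slots and lasts $\log N$, up to one tick. It has $b$ *rounds*. During a period one of $B_1,\dots,B_\ell$ *rests*, and each round gives one slot to each of the other $\ell-1$ blocks, in a fixed order. The blocks rest in turn, each for two consecutive periods, which we call a *double period*.

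Each period also contains two *passes*:

- $b$ slots for the resting block, inserted in the middle third of the last round;
- $b_0$ slots for $B_0$, inserted in the middle third of round $\lfloor b/2\rfloor$.

The slots of a pass are spaced exactly $m$ apart, so they all use the same $y_l$, which we may choose. There is room for this because $bm=o(\ell)$. Simultaneous slots involve different blocks and different $y_l$, so they do not interfere.

An ordinary slot advances its block by one step of the chain of Lemma 9. The two passes of a resting block will together divide its lattice by $N^2=\gamma^{2b}$, which makes up for the $2b$ rounds it misses.

Round $j$, counted from $0$, lies between the times $(j-o(1))\log\gamma$ and $(j+1+o(1))\log\gamma$. Hence an active block always carries $\gamma^iL_i$, for some $i$, dilated by a factor between $\gamma$ and $\gamma^5$. During a slot, this refers to the finer of its two lattices.

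Consider a slot with new vector $v$, linear form $\varphi$ and multiplier $N'$. Its two jumps have sizes
$$\lesssim\|v\|/\|y_l\|\qquad\text{and}\qquad\|\varphi\|\,\|N'y_l\|,\tag{5.2}$$
each measured at the time of the jump. For an ordinary slot, both are $\lesssim\eta$ by (5.1) and Lemma 9 c).

### 5.3. Passes and resets

**Lemma 10 (Pass).** *Let $(e_i)$ be a basis of a block, with $\|e_i\|\lesssim K$, $\|e_i^*\|\lesssim1$ and $\|e_1\|\lesssim1$. Suppose that, when its pass begins, the lattice of the block has a basis*
$$c_i=N\sum_{j\le i}R_{ji}e_j,\qquad\tfrac13\le R_{ii}\le3,\qquad\|c_i^*\|\lesssim1/N.$$
*Then the pass can replace this lattice by $\langle e_i\rangle$, transported by the flow. Its multipliers $N_i$ are the integers nearest to $NR_{ii}$.*

*Proof.* Define $v_i=(c_i-z_i)/N_i$ successively. Here $z_i\in\langle v_1,\dots,v_{i-1}\rangle$ is obtained by rounding the coordinates of $c_i-NR_{ii}e_i$ in that basis. By induction, $\|v_i-e_i\|\lesssim K/N$.

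Slot $i$ divides the basis vector $c_i-z_i$ by $N_i$. Its linear form is $c_i^*$. Lengths in $X$ change by a factor $1+o(1)$ during the pass.

By (5.2), the first slot can begin, and the last slot can end, at the usual boundaries of ticks. We move each change between consecutive slots earlier by less than one tick, to the moment when the multiplied vector $y_l$ has length $\sqrt N$. Both quantities in (5.2) are then $\lesssim K/\sqrt N\le\eta$. A final jump sends $v_i$ to $e_i$. ∎

All resets are made at boundaries of ticks outside the passes, when the lattice is a direct sum over the blocks and $Y$.

**Resets within a block.** At the start of a double period, let $B$ be the resting block. Take a reduced basis $S=S_0D$ of its lattice, where $D$ is the diagonal matrix of lengths. Put the two shortest vectors first and last. They have length $\lesssim1$ by Lemma 9 a).

Make the reset $(B,B)$. Since $\|F\|\le\eta^{2/3}$, we can factor
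$$S_0^{-1}(\mathrm{Id}+F)S_0=\mathcal L\,\mathcal U,$$
with $\mathcal L$ lower triangular, $\mathcal U$ upper triangular, and both within $\lesssim\eta^{2/3}$ of the identity. Let $E$ be either $\mathrm{Id}$ or $\operatorname{diag}(2,1,\dots,1)$.

Up to the scalar factors due to the flow and to division by $N$, the two passes perform
$$S_0\mathcal L\,\mathcal UD\ \longrightarrow\ S_0\mathcal LDE\ \longrightarrow\ S_0D.$$
Lemma 10 applies to the first in the natural order, and to the second in the reverse order. So the block returns exactly to its chain lattice, divided by $N^2$. We treat $B_0$ in the same way in every double period, with $E=\mathrm{Id}$.

**Resets between blocks.** At one quarter of a period, $B_0$ has $\lambda\gtrsim N^{3/4}$, while every other block has $\mu\lesssim KN^{1/4}$. At three quarters, the same holds with the resting block in place of $B_0$. Lemma 3 gives free resets $(I,J)$, where $J$ is the coarse block and $I$ is any other block.

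We also make the reset $(Y,Y)$ once per period. Both rules of Section 3 are then satisfied.

### 5.4. The lattice in $Y$, and the conclusion

In a double period with $E=\mathrm{Id}$, the basis $(y_l)$, viewed at boundaries of ticks, changes by a relative amount at most $\eta^{1/2}$. With the other choice of $E$, the first pass in addition halves one $y_l$, and the second doubles one $y_{l'}$. We choose $l$ and $l'$ freely.

At the start of each double period, the covolume in $X$ has its initial value. Indeed, a tick multiplies it by $N^m$, an ordinary slot divides it by $N$, and each pair of passes, together with its reset, has the same effect as equally many ordinary slots. By Lemma 2, the covolume in $Y$ is then within a factor $2$ of $\eta^{-2m}$.

We work in cycles of $d^2$ double periods. Suppose that, at the start of a cycle, all successive minima in $Y$ are $\approx\eta^{-2}$. Choose a reduced basis $(y_l)$ afresh. There are integers $k_l$, with $\sum k_l=0$ and $\sum|k_l|\le d^2$, such that the numbers $2^{k_l}\|y_l\|$ are within a factor $4$ of one another. We realize these factors during the cycle, by halvings and doublings. Thus (5.1) holds throughout the cycle.

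At its end, the lengths are within a factor $5$ of one another, and the normalized basis has moved by at most $d^3\eta^{1/2}$. Together with the covolume bound, this shows that the successive minima are again $\approx\eta^{-2}$. The constants here depend only on Seysen's theorem, and not on those at the start of the cycle. So (5.1) holds forever.

It remains to check admissibility. By Lemma 1, the $X$-component of a lattice vector lies in the direct sum of the block lattices, where we take the finer lattice in each block engaged in a slot.

These lattices are admissible. For active blocks this was seen in 5.2. For the resting block and for $B_0$, they are within relative distance $\eta^{1/2}$ of sublattices of lattices of minimum at least $\gamma$.

If the $X$-component vanishes, the vector lies in the lattice generated by the $y_l$, each taken with the multiplier of its current slot. This lattice has minimum $\gtrsim\eta^{-2}$.

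So the path is admissible, and Lemma 2 applies. Since $d/M=O(d^{1-\theta})$, Theorem 2 holds for $\rho>\kappa$. ∎

## 6. Demonstration of the Theorem on Several Orders

A *$j$-line* is a nonempty intersection of $V$ with a line of direction $(1,j)$. It occupies consecutive columns, and there are at most $(j+1)w$ such lines.

Let $(\Sigma_jz)_v$ be the sum of $z_{v'}$ over the points $v'$ to the left of $v$ on its $j$-line. Put
$$E_j=\mathrm{Id}-\Delta_j,\qquad T_j=\mathrm{Id}+\Sigma_jE_j,\qquad T'_j=\Delta_j-\Sigma_j^{\mathsf T}E_j .$$

**a)** Let $\prec_j$ order the points $(c,k)$ by increasing value of $k-(j+\frac12)c$, with ties broken arbitrarily. On an $i$-line, this order goes from left to right if $i>j$, and from right to left if $i\le j$. So every factor of $\Phi_j$ is lower triangular for $\prec_j$, and the diagonals multiply to $\Delta_1\cdots\Delta_j$.

**b)** The coordinate $((T_j-T'_j)z)_v$ is the sum of $E_jz$ over the whole $j$-line of $v$. Define $W$ by requiring, for every $j$, that $E_jT_{j+1}\cdots T_Mz$ have sum zero on every $j$-line. Then $\Phi_jz=\Phi_{j-1}z$ on $W$. The number of equations is at most $\sum_j(j+1)w\le2M^2w$.

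**c)** The assertion is clear for $T_j$ and $T'_j$. On one line, let $\delta_1,\delta_2,\dots$ be the entries of $\Delta_j$. Solving $y=T_jz$ from the left, and $y=T'_jz$ from the right, gives respectively
$$z_k=y_k-\sum_{i<k}(1-\delta_i)\,\delta_{i+1}\cdots\delta_{k-1}\,y_i,$$
$$z_k=\frac{y_k}{\delta_k}+\sum_{i>k}\frac{\delta_i^{-1}-1}{\delta_k\cdots\delta_{i-1}}\,y_i .$$
The coefficients have the stated form. This proves Theorem 3, and with it Theorems 2 and 1. ∎

## 7. Bibliography and related themes

The closest earlier work concerns $m=1$. Furtwängler [F] bounded $c(1,n)$ from below by $|\Delta|^{-1/2}$, where $\Delta$ is the discriminant of a real field of degree $n+1$. Davenport [Dav] identified $1/c(1,n)$ with the critical determinant of a star body. Cassels [C] improved Furtwängler's bound by inscribing large parallelepipeds, and Cusick [Cu], Krass [Kr] and Basalov [B] developed this method. These bounds are limited by the exponential growth of discriminants.

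Section 2 is a dynamical form of Davenport's argument, through Dani's correspondence [Dan]. Kleinbock [K] has recently studied the set of all values $c(A)$ in fixed dimension. The neighbourhood of the set of perfect cube packings, described by Hajós's theorem [H], is also central in the work of Strömbergsson and Yu [SY] on improvements of Dirichlet's theorem.

Theorem 3 has relatives in information theory. Khina, Livni, Hitron and Erez [KLHE] triangularize several matrices at once by unitary maps, after enlarging the dimension and discarding a few coordinates. Buys, Polak and Zuiddam [BPZ] use almost perfect lattice packings of cubes to study Shannon capacity.

The treatment of the two kinds of shears in Lemma 2 is the classical shadowing argument of Anosov and Bowen. That argument does not control errors that commute with the flow. The resets serve this purpose.

We have not optimized $\theta$, and the finer order of $c(m,n)$ is not determined here. In particular, we do not know whether a lower bound by a fixed negative power of $m+n$ holds.
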